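# The high-frequency Helmholtz equation in heterogeneous media can be solved in nearly linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a finite element discretisation of $-\nabla\cdot(A\nabla u)-k^2nu=f$ on a Lipschitz domain in $\mathbb R^d$, with piecewise $C^{1,1}$ coefficients and an unstructured mesh satisfying the usual pollution condition. Let $N$ be the number of nodes and $1/\kappa$ the discrete inf-sup constant. We prove that the linear system can be solved to relative accuracy $\tau$ in
$$O\big((N+\kappa k^{d-1})(\log k)^{C}\log(1/\tau)\big)$$
arithmetic operations, including all setup. No absorption is needed. For nontrapping problems $\kappa=O(k)$, so the cost is $N$ up to logarithms, uniformly in $k$. With $hp$ elements it is $k^d$ up to logarithms. In three dimensions this improves the general bound $k^4$ to the optimal $k^3$.

## 1. Introduction

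Multigrid solves the discrete Poisson equation in time proportional to the number of unknowns. The central question about Helmholtz solvers is whether the same is possible, up to logarithms, as the wavenumber $k$ tends to infinity. We show that it is.

### 1.1 Previous results

Gong, Graham and Spence [12] proved that a one-level Schwarz preconditioner for the heterogeneous equation gives a number of GMRES iterations independent of $k$. Their theorem requires replacing $k^2$ by $k^2+i\varepsilon$, with $|\varepsilon|$ at least a large multiple of $k/\delta$, where $\delta$ is the overlap. It also assumes exact subdomain solves, and they leave open the rigorous analysis of fast methods for these.

Later work removed the absorption.

- One-level methods with perfectly matched layers (PML) on fixed subdomains converge in boundedly many iterations for nontrapping problems [7]. Each subdomain problem is then a full-size Helmholtz problem. With small subdomains, about $k$ iterations are observed [25].
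- Several two-level methods provably converge in $O(1)$ or $O(\log k)$ iterations; see Galkowski, Spence and Tournier [9] and the references there. They require the solution of a global indefinite coarse problem that resolves the waves.

Nearly linear running times have been reported for sweeping methods [6, 26]. Ray-based methods [14, 23] perform well in smooth media, and fast boundary integral methods are available for piecewise constant media. To our knowledge, no nearly linear bound on the total cost has been proved for general heterogeneous media.

The table lists the general bounds that we know of, for $N\sim k^d$ and $\kappa\sim k$. Factors $k^{o(1)}$ are omitted.

| Method | $d=2$ | $d=3$ |
|---|---|---|
| Nested dissection [11] | $k^3$ | $k^6$ |
| Nested dissection with fast matrix multiplication [2] | $k^{\omega}$ | $k^{2\omega}$ |
| Conjugate gradients on the normal equations, with a Poisson preconditioner | $k^3$ | $k^4$ |
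| This paper | $k^2$ | $k^3$ |

Here $\omega\ge2$ is the matrix multiplication exponent, for which $\omega\le 9/4$ was recently announced [17].

### 1.2 The main theorem

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded Lipschitz domain, and put
$$a(u,v)=\int_\Omega\big(A\nabla u\cdot\nabla\bar v-k^2nu\bar v\big)-ik\int_{\partial\Omega}\beta u\bar v,\qquad \|v\|_{1,k}^2=\|\nabla v\|_{L^2}^2+k^2\|v\|_{L^2}^2 .$$
Fix constants $C_0,C_1\ge1$. Subject to the following hypotheses, all data except $\Omega$ may depend on $k$.

**(H1) Coefficients.** The matrix $A$ and the functions $n,\beta$ are complex valued, measurable and bounded by $C_0$. Also $\operatorname{Re}(\zeta^*A\zeta)\ge\zeta^*\zeta/C_0$ for all $\zeta\in\mathbb C^d$.

**(H2) Piecewise smoothness.** There is a compact set $\Gamma$ with $\partial\Omega\subset\Gamma\subset\overline\Omega$ whose $r$-neighbourhood has volume at most $C_0r$ for $0<r\le1$. In $\Omega\setminus\Gamma$, the first and second weak derivatives of $A$ and $n$ are bounded by $C_0$.

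**(H3) Elements.** The mesh is conforming and simplicial. Its elements $T=F_T(\hat T)$ have diameters $h_T\le h$, where $\hat T$ is the unit simplex. Each $F_T$ extends holomorphically to the polydisc of radius $1/(C_0h_T)$, with $\|F_T'\|\le C_0h_T$ there and $\|(F_T')^{-1}\|\le C_0/h_T$ on $\hat T$.

The space $V$ consists of the continuous mapped polynomials of degree $p$ that vanish on a given, possibly empty, union of boundary faces. We use a nodal basis whose Lebesgue constant on each element is at most $C_0p^{C_0}$. The number of nodes is $N$.

**(H4) Resolution.** We have $p\le C_1\log k$, $N\le k^{C_1}$, and
$$k\,(C_*kh/p)^{2p}\le C_1 .$$
The constant $C_*$ depends only on $\Omega$ and $C_0$, and is fixed in §4.2.

**(H5) Stability.** For some $1\le\kappa\le k^{C_1}$,
$$\|u\|_{1,k}\le\kappa\sup_{0\ne v\in V}\frac{|a(u,v)|}{\|v\|_{1,k}}\qquad(u\in V).$$

These hypotheses allow obstacles, corners, material interfaces, impedance conditions and strongly elliptic absorbing layers. For fixed $p$, (H3) holds on every shape-regular affine mesh, including locally refined ones. Also for fixed $p$, the displayed condition in (H4) is the standard pollution condition $k^{2p+1}h^{2p}=O(1)$ used in [12].

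We count operations in exact real arithmetic, with elementary functions at unit cost. Let $\mathsf A$ be the Galerkin matrix. We identify functions in $V$ with their vectors of nodal values.

**Theorem 1.** *Assume (H1)–(H5). There are constants $C,k_0$ and an algorithm, depending only on $\Omega,C_0,C_1$, with the following property for $k\ge k_0$. The input is $k$, $\kappa$, the mesh with its nodes, the matrix $\mathsf A$, and the list of cells of the grid $k^{-1}\mathbb Z^d$ that meet $\Gamma$. The algorithm sets up a linear preconditioner $\mathsf P$ such that*
$$\|(I-\mathsf P\mathsf A)v\|_{1,k}\le\tfrac12\|v\|_{1,k}\qquad(v\in V).$$
*The setup, and each application of $\mathsf P$, take at most $C(N+\kappa k^{d-1})(\log k)^C$ operations.*

*Consequently $\mathsf Au=f$ can be solved, for any $f$, to relative error $\tau\le1/2$ in $\|\cdot\|_{1,k}$ using at most*
$$C\,(N+\kappa k^{d-1})(\log k)^C\log(1/\tau)$$
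*operations.*

The algorithm uses one randomised ingredient, a fast solver for a graph Laplacian, which succeeds with high probability. If $k\min_Th_T\ge(\log k)^{-C_1}$, this ingredient is not needed and the algorithm is deterministic.

The cost is nearly linear in $N$ whenever $\kappa=O(k)$. This bound is known in the following cases. In the first two, the continuous problem is assumed to satisfy the nontrapping estimate $\|u\|_{1,k}\le C\|f\|_{L^2}$.

1. **The $h$-version.** Let $p$ be fixed, let the boundary, interfaces and piecewise coefficients be sufficiently smooth, and let $k(kh)^{2p}$ be small. Then $\kappa=O(k)$; see [8] and [21, Corollary 5.11].
2. **The $hp$-version.** In the piecewise analytic setting of [3], take a quasi-uniform mesh with $kh/p$ a small constant and $p$ a large multiple of $\log k$. The Galerkin method is then quasi-optimal [3], so $\kappa=O(k)$ [21, Corollary 5.10]. Here $N=O(k^d)$, and Theorem 1 solves the system deterministically in $O(k^d(\log k)^C\log(1/\tau))$ operations.
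3. **Absorption.** In the setting of [12], $\kappa=O(k^2/|\varepsilon|)$ on every mesh [12, Lemma 3.3]. Thus $\kappa=O(k)$ when $|\varepsilon|\ge ck$, whether or not the medium is trapping.

### 1.3 Idea of the proof

We first reduce the system to a scalar equation on a lattice with $O(1)$ points per wavelength. A damped iteration $G$ for this equation needs about $k$ steps to carry a wave across the domain. By repeated squaring, it suffices to apply a few powers $G^m$ with $m$ up to about $k$. We do this in nearly linear time by two counting arguments.

*Away from $\Gamma$*, the damping makes $G^m$ annihilate all but a fraction $m^{-1/2}$ of the wave packets of width $\sqrt m$. On the surviving packets, $G^m$ is close to a polynomial of degree about $\sqrt m$ in a sparse matrix. These two factors cancel.

*Near $\Gamma$*, we write $G^m=(G^{m/4})^4$ and recurse. Each level makes four times as many calls on a layer four times thinner. These factors also cancel.

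No rays are traced, so caustics, glancing and diffraction need no separate treatment.

Several ingredients come from earlier work:

- the count of relevant wave packets, which appears as an approximation result in [4];
- the frame, from [5];
- smoothing $C^{1,1}$ coefficients at scale $k^{-1/2}$, from [20];
- a boundary recursion, used for constant stencils in [1];
- repeated squaring, used for Laplacians in [18];
- preconditioning by weak absorption, analysed in [10];
- making the form coercive by adding a smoothing term, as in [8], and localising the resulting solutions, as in [15, 19].

## 2. Conventions and the lattice theorem

We write $|x|$ for the maximum norm and $B(x,r)$ for the corresponding closed ball. The notations $x\lesssim y$ and $x=\tilde O(y)$ mean $|x|\le C(\log k)^Cy$. A quantity is *negligible* if its absolute value or norm is $O(k^{-J})$ for every $J$. In §§2–3, $K$ takes the place of $k$ in these definitions. Both are always assumed large.

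Every linear map that we apply is a fixed sequence of additions and multiplications by precomputed scalars. Running this sequence backwards with conjugated scalars applies the adjoint at comparable cost.

Let $e(t)=\exp(-1/(1-t^2))$ for $|t|<1$, and $e(t)=0$ otherwise. Put
$$\varphi(x)=\prod_{i=1}^d e(x_i)\Big(\sum_{j\in\mathbb Z}e(x_i-j)^2\Big)^{-1/2}.$$
This function is even, positive for $|x|<1$, and zero elsewhere. It satisfies
$$\sum_{j\in\mathbb Z^d}\varphi(x-j)^2=1,\qquad|\partial^\alpha\varphi|\le C^{|\alpha|+1}(\alpha!)^2. \tag{1}$$
We use the standard fact that such Gevrey bounds are preserved by products and by composition with analytic functions.

Fix $C_2\ge1$. Let $K$ be a power of two, and put $X=(\mathbb Z/K\mathbb Z)^d$ and $L=\lceil(\log K)^{C_2}\rceil$. Consider an operator on $\ell^2(X)$ and its symbol:
$$(Sv)(x)=\sum_{|z|\le L}S_z(x)v(x+z),\qquad s(x,\theta)=\sum_{|z|\le L}S_z(x)e^{iz\cdot\theta},\qquad |S_z(x)|\le L .$$
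For a nonempty set $\Sigma\subset X$, put $\rho(x)=\operatorname{dist}(x,\Sigma)$ and $X_r=\{\rho\le r\}$. Assume the following for some $1\le R\le K$.

**(L1)** $\#X_r\le LK^dr/R$ for $r\ge1$.

**(L2)** If $|y|<\rho(x)$, then $|S_z(x+y)-S_z(x)|\le L|y|/R$. If also $|y|\le\sqrt R$, then
$$|S_z(x+y)-2S_z(x)+S_z(x-y)|\le L/R .$$

**(L3)** If $x\notin\Sigma$ and $t\ge R^{-1/2}$, then $\{\theta\in[-\pi,\pi]^d:|s(x,\theta)|\le t\}$ has measure at most $Lt$.

**Theorem 2.** *Assume (L1)–(L3) and $\|S^{-1}\|\le\kappa$. Given $S,\Sigma,R,\kappa$ and $0<\tau\le1/2$, and after a precomputation of cost $\tilde O(K^d)$, one can apply a linear map $S^\sharp$ with $\|I-SS^\sharp\|\le\tau$ at cost*
$$\tilde O\big(K^d(1+\kappa/R)\log(1/\tau)\big).$$

No symmetry or sign condition is imposed on $S$. Theorem 1 uses the case $R=K$.

## 3. Proof of Theorem 2

Put $q=\lceil\log^2K\rceil$, so that $2^{-q}$ is negligible.

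### 3.1 Smoothing and symmetrising

Let $\Delta_i$ be the forward difference in direction $i$. Call a function $f$ on $X$ *$\ell$-smooth* if, for some $L_1\lesssim1$,
$$\|\Delta_i^jf\|_\infty\le L_1(L_1/\ell)^j\qquad(1\le i\le d,\ 0\le j\le q).$$
This property is preserved by translation, conjugation and sums of $\tilde O(1)$ terms. By the discrete Leibniz rule, it is also preserved by products of boundedly many factors.

Let $\eta_r$ be the probability distribution on $\mathbb Z^d$ proportional to $\varphi(\cdot/r)$. Thus $\eta_1$ is the unit mass at $0$. By (1),
$$\|\Delta_i^j\eta_r\|_{\ell^1}\le Cq(Cq^2/r)^j\qquad(j\le q).$$
Hence $\eta_r*f$ is $\ell$-smooth whenever $r\ge\ell$ and $|f|\lesssim1$.

The function $\zeta_r=\eta_r*1_{\{\rho>2r\}}$ vanishes where $\rho\le r$ and equals $1$ where $\rho\ge3r$. Define an operator $\tilde S$ by
$$\tilde S_z=S_z+\sum_{r=2,4,8,\dots;\ r\le\sqrt R}\zeta_r\cdot\big((\eta_r-\eta_{r/2})*S_z\big).$$
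The kernels are even, so the second part of (L2) bounds each summand by $L/R$. Therefore
$$|\tilde S_z-S_z|\lesssim1/R,\qquad\|\tilde S-S\|\lesssim1/R. \tag{2}$$
If $\ell\le\sqrt R$ is a power of two, the terms with $r\le\ell$ telescope on $\{\rho\ge3\ell\}$. It follows that
$$\tilde S_z\text{ agrees on }\{\rho\ge3\ell\}\text{ with an }\ell\text{-smooth function}. \tag{3}$$

For a matrix or a number $Z$, put
$$\mathcal H(Z)=\alpha\begin{pmatrix}0&Z\\Z^*&0\end{pmatrix}.$$
Choose $0<\alpha\le1$ with $\alpha^{-1}\lesssim1$, so that $\alpha\|\tilde S\|\le1/2$ and $\alpha|s|\le1/2$.

The Hermitian operator $H=\mathcal H(\tilde S)$ acts on $\ell^2(X;\mathbb C^2)$ by
$$(Hv)(x)=\sum_{|z|\le L}H_z(x)v(x+z).$$
The off-diagonal entries of $H_z(x)$ are $\alpha\tilde S_z(x)$ and $\alpha\overline{\tilde S_{-z}(x+z)}$, and its diagonal entries are zero.

Finally, define
$$g(\lambda)=1+i\lambda-\lambda^2,\qquad G=g(H).$$
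For real $\lambda$ we have $|g(\lambda)|^2=1-\lambda^2+\lambda^4$, so
$$|g(\lambda)|\le e^{-\lambda^2/4},\qquad|g'(\lambda)|\le2\qquad(-2/3\le\lambda\le2/3). \tag{4}$$
In particular $\|G\|\le1$. Each application of $G$ enlarges supports by at most $2L$.

### 3.2 Discarding the damped modes

**Lemma 3.** *Let $M=D+E$, where $D$ and $E$ are Hermitian matrices of dimension $O(K^d)$, made of $2\times2$ blocks. Assume that:*

- *$D$ is block diagonal, and its $i$th block has eigenvalues $\pm\sigma_i$ with $0\le\sigma_i\le1/2$;*
- *$\|E\|\le\gamma\le1/8$, and $E_{ij}=0$ whenever $|\sigma_i-\sigma_j|>\gamma$.*

*Let $P$ be the coordinate projection onto $\{i:\sigma_i\le(q+3)\gamma\}$. If $4q\gamma^{-2}\le m\le K$, then $g(M)^m-Pg(PMP)^mP$ is negligible.*

*Proof.* Put $M_0=D+PEP$ and $f=g^m$. By (4), $f$ is $2m$-Lipschitz on $[-2/3,2/3]$, and $|f(\lambda)|\le2^{-q}$ for $\gamma\le|\lambda|\le2/3$.

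Let $P_j$ be the projection onto $\{\sigma_i>j\gamma\}$. Then $P_jE=P_jEP_{j-1}$, and the same holds with $PEP$ in place of $E$. Let $v$ be a unit eigenvector of $M$ or of $M_0$, with eigenvalue $|\lambda|\le\gamma$. For $j\ge3$, the eigenvalue equation gives
$$2\gamma\|P_jv\|\le\|P_j(D-\lambda)v\|\le\gamma\|P_{j-1}v\|.$$
Thus $\|P_{q+2}v\|\le2^{-q}$. Since $(M-M_0)(I-P_{q+2})=0$, we obtain
$$\|(M-M_0)v\|\le2^{-q}. \tag{5}$$

Now take any unit eigenvectors $Mv=\lambda v$ and $M_0v_0=\lambda_0v_0$. Then
$$\langle(f(M)-f(M_0))v,v_0\rangle=(f(\lambda)-f(\lambda_0))\langle v,v_0\rangle.$$
If $|\lambda|$ and $|\lambda_0|$ both exceed $\gamma$, this has modulus at most $2^{1-q}$. Otherwise (5) applies to $v$ or to $v_0$, and the modulus is at most
$$2m\,|(\lambda-\lambda_0)\langle v,v_0\rangle|=2m\,|\langle(M-M_0)v,v_0\rangle|\le2m2^{-q}.$$
So every entry of $f(M)-f(M_0)$, with respect to a pair of orthonormal bases, is negligible. The dimension is $O(K^d)$, so the norm is negligible too.

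Finally, $f(M_0)=Pf(PMP)P+f(D)(I-P)$, and the last term has norm at most $2^{-q}$. ∎

### 3.3 Powers of $G$ away from $\Sigma$

**Lemma 4.** *Let $m\le R$ be a power of four. At cost $\tilde O(K^d)$ one can set up a linear map $F_m$ with these properties.*

1. *$(F_m-G^m)1_{\{\rho>3Lm\}}$ is negligible.*
2. *Applying $F_m$ costs $\tilde O(K^d)$. On vectors supported in $X_r$ it costs $\tilde O(K^d(r+m)/R)$.*

*Proof.* If $m\lesssim1$, we can take $F_m=G^m$ and use (L1). So write $m=\ell^2$ and assume $\ell\ge8L$. We shall use the case $m\lesssim 1$ once more in Step 4.

**Step 1: wave packets.** The *centres* are the points $a\in(\ell\mathbb Z/K\mathbb Z)^d$ with $\rho(a)>6\ell$. The *frequencies* are the $(2\ell)^d$ points $\theta\in((\pi/\ell)\mathbb Z/2\pi\mathbb Z)^d$. Put $\varphi_a(x)=\varphi((x-a)/\ell)$ and
$$(Uv)(a,\theta)=(2\ell)^{-d/2}\sum_x\varphi_a(x)e^{-i\theta\cdot x}v(x).$$
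By Parseval's identity, $U^*U$ is multiplication by $\chi=\sum_a\varphi_a^2$. We have $0\le\chi\le1$, and $\chi=1$ where $\rho\ge7\ell$. Using the fast Fourier transform, $U$ and $U^*$ cost $\tilde O(\ell^d)$ per centre.

Let $D$ be block diagonal with blocks $\mathcal H(s(a,\theta))$. We claim that
$$Z:=UH-DU\quad\text{satisfies}\quad\|Z\|\lesssim1/\ell. \tag{6}$$
Write $\mathcal H(s(a,\theta))=\sum_zH_z^ae^{iz\cdot\theta}$. By (2) and (L2),
$$\|H_z(x)-H_z^a\|\lesssim\ell/R\le1/\ell\qquad(|x-a|\le\ell).$$
A change of summation variable gives
$$(Zv)(a,\theta)=\sum_ze^{iz\cdot\theta}(2\ell)^{-d/2}\sum_xe^{-i\theta\cdot x}\big[\varphi_a(x-z)H_z(x-z)-\varphi_a(x)H^a_z\big]v(x).$$
The bracket is $\tilde O(1/\ell)$ and is supported in $|x-a|<2\ell$. Cover this set by $2^d$ cubes of side $2\ell$, and apply Parseval's identity on each. There are $\tilde O(1)$ values of $z$, and the supports have bounded overlap as $a$ varies. This proves (6).

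**Step 2: an exact intertwining.** Put $\Pi=UU^*$ and
$$Q=ZU^*=UHU^*-D\Pi,\qquad E=Q+Q^*-\tfrac12(\Pi Q+Q^*\Pi). \tag{7}$$
Then $E$ is Hermitian and $\|E\|\lesssim1/\ell$.

Let $v$ be supported in $\{\rho\ge8\ell\}$. Then $\chi v=v$ and $\chi Hv=Hv$. Hence $\Pi Uv=Uv$, $QUv=Zv$, and
$$\Pi QUv=U(\chi H-U^*DU)v=U(H\chi-U^*DU)v=Q^*Uv.$$
It follows that $EUv=Zv$, that is, $(D+E)Uv=UHv$.

Now let $v$ be supported in $\{\rho>3Lm\}$. For $j\le2m$, the vector $H^jv$ is supported in $\{\rho\ge8\ell\}$. Since $g^m$ has degree $2m$, we conclude that
$$G^mv=U^*g(D+E)^mUv. \tag{8}$$

**Step 3: sparsity.** The block of $UHU^*$ in position $((a,\theta),(a',\theta'))$ is
$$(2\ell)^{-d}\sum_ze^{iz\cdot\theta'}\sum_x\varphi_a(x)H_z(x)\varphi_{a'}(x+z)\,e^{i(\theta'-\theta)\cdot x}. \tag{9}$$
It vanishes unless $|a-a'|\le2\ell$. By (3), the amplitude in the inner sum is $\ell$-smooth. Summing by parts $q$ times bounds each entry of the inner sum by
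$$K^dL_1\Big(\frac{\pi L_1}{2\ell\,|\theta-\theta'|}\Big)^q,$$
where distances between frequencies are taken modulo $2\pi$. This is negligible when $|\theta-\theta'|>\pi L_1/\ell$. The same statements hold for $\Pi$.

Delete these negligible blocks from $UHU^*$ and $\Pi$, and insert the results in (7). This gives a Hermitian matrix $E'$ with $E'-E$ negligible. It couples only indices with
$$|a-a'|\le4\ell,\qquad|\theta-\theta'|\lesssim1/\ell. \tag{10}$$
In particular, $E'$ has $\tilde O(1)$ nonzero entries per row.

The inner sum in (9) depends on the frequencies only through $\theta'-\theta$. So for each centre $a$ we need only $\tilde O(1)$ inner sums, each with $O(\ell^d)$ terms. Hence $D$ and $E'$ can be computed at cost $\tilde O(K^d)$.

**Step 4: compression.** Put $\sigma(a,\theta)=\alpha|s(a,\theta)|$. The function $s$ is $\tilde O(1)$-Lipschitz in $\theta$. Together with (L2), this shows that $\sigma$ changes by $\tilde O(1/\ell)$ between indices satisfying (10).

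Choose $\gamma=(\log K)^C/\ell$, with $C$ so large that $\gamma$ bounds this change, $\gamma\ge\max(\|E\|,\|E'\|)$, and $m\gamma^2\ge4q$. Put $t=(q+4)\gamma$. If $t>1/8$ then $m\lesssim1$, a case already treated. So assume $t\le1/8$.

Both $g(D+E)$ and $g(D+E')$ are contractions, so their $m$th powers differ by at most $3m\|E-E'\|$. Apply Lemma 3 to $M=D+E'$. Up to a negligible error, we may then replace $g(D+E)^m$ in (8) by $Pg(PMP)^mP$. Moreover,
$$\|PMP\|\le t\lesssim1/\ell .$$

For each centre $a$, the projection $P$ retains only $\tilde O(\ell^{d-1})$ frequencies. Indeed, the retained frequencies are the centres of disjoint cubes of side $\pi/\ell$ on which $|s(a,\cdot)|\lesssim1/\ell$. Since $1/\ell\ge R^{-1/2}$, (L3) bounds the total volume of these cubes by $\tilde O(1/\ell)$.

**Step 5: lowering the degree.** On the complex disc $|\lambda|\le2t$ we have $|g(\lambda)|^m\le e^{3mt}$. This disc contains the Bernstein ellipse with parameter $2$ for the interval $[-t,t]$. Hence the Chebyshev interpolant $f_J$ of $g^m$ of degree $J$ has error at most $4e^{3mt}2^{-J}$ on $[-t,t]$ [24, Theorem 8.2]. This is negligible for
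$$J=\lceil5mt\rceil+q\lesssim\ell .$$
The Chebyshev coefficients cost $O(J^2)=\tilde O(K)$ to compute. Define
$$F_m=U^*Pf_J(PMP)PU .$$
Property 1 follows from Steps 2–4 and this error bound.

We apply $f_J(PMP)$ by the three-term recurrence. This takes $J$ multiplications by $PMP$, each costing $\tilde O(\ell^{d-1})$ per centre. So $F_m$ costs $\tilde O(\ell^d)$ per centre, and $\tilde O(K^d)$ in total.

If the input is supported in $X_r$, then by (10) only centres with $\rho(a)\le r+\ell+4\ell J$ are involved. Since $\ell J\lesssim m$, (L1) bounds their number by $\tilde O(\ell^{-d}K^d(r+m)/R)$. We sort the sites and the centres by $\rho$ in advance, so that only the relevant ones are visited. This proves property 2. ∎

### 3.4 Powers of $G$ everywhere

**Lemma 5.** *After a precomputation of cost $\tilde O(K^d)$, one can apply $G^m$ with negligible error at cost $\tilde O(K^d)$, for every power of four $m\le R$.*

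*Proof.* Let $\psi_m$ and $\chi_m$ be multiplication by the indicator functions of $X_{3Lm}$ and $X_{20Lm}$ respectively. For $j\le m$, vectors in the range of $G^j\psi_m$ are supported in $X_{5Lm}$, where $\chi_{m/4}=1$. Thus, for $m\ge4$,
$$G^m=G^m(I-\psi_m)+\big(\chi_{m/4}G^{m/4}\chi_{m/4}\big)^4\psi_m .$$
Accordingly, define $G_1=G$ and
$$G_m=F_m(I-\psi_m)+\big(\chi_{m/4}G_{m/4}\chi_{m/4}\big)^4\psi_m .$$

*Error.* Let $\epsilon$ be a common negligible bound for the errors in Lemma 4, and put $e_m=\|G_m-G^m\|$. As long as $e_{m/4}\le1/10$,
$$e_m\le\epsilon+(1+e_{m/4})^4-1\le\epsilon+5e_{m/4}.$$
By induction $e_m\le m^2\epsilon$, which is negligible.

*Cost.* Let $c_m$ be the cost of applying $\chi_mG_m\chi_m$ to a vector stored on $X_{20Lm}$. By (L1) and Lemma 4,
$$c_1\lesssim K^d/R,\qquad c_m\le4c_{m/4}+\tilde O(K^dm/R).$$
Divide by $m$ and sum over the $O(\log K)$ levels. This gives $c_m\lesssim K^dm/R$. On an arbitrary vector, $G_m$ therefore costs $\tilde O(K^d)+4c_{m/4}=\tilde O(K^d)$. ∎

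### 3.5 Conclusion

Put $\mu=1/R$ and
$$Y=((1+\mu)I-G)^{-1}=(\mu I+H^2-iH)^{-1}.$$
The spectral theorem gives $\|Y\|\le R$, $\|HY\|\le1$ and $\|Y^{-1}\|\le2$.

Choose $j$ with $qR\le2^j<2qR$. Then $(1+\mu)^{-2^j}\le2^{-q}$, and
$$Y\big(I-(1+\mu)^{-2^j}G^{2^j}\big)=\frac1{1+\mu}\prod_{l=0}^{j-1}\big(I+(1+\mu)^{-2^l}G^{2^l}\big).$$
Each $G^{2^l}$ on the right is a product of at most $4q$ of the powers in Lemma 5. Replace these by their approximations. The exact factors have norm at most $2$, and $2^j\lesssim K$, so the total error is negligible. We obtain a map $\tilde Y$ of cost $\tilde O(K^d)$ with $\tilde Y-Y$ negligible. Equivalently, $\tilde Y=Y(I+E_0)$ with $E_0$ negligible.

By (2), $\|\mathcal H(S)-H\|\lesssim1/R$. Also $\|\mathcal H(S)^{-1}\|\lesssim\kappa$. Therefore
$$\|\mathcal H(S)Y\|\le\|HY\|+\|\mathcal H(S)-H\|\,\|Y\|\lesssim1,$$
$$\|Y^{-1}\mathcal H(S)^{-1}\|\le\mu\|\mathcal H(S)^{-1}\|+2\|H\mathcal H(S)^{-1}\|\lesssim1+\kappa/R .$$
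So $W=\mathcal H(S)\tilde Y$ satisfies $\|W\|\lesssim1$ and $\|W^{-1}\|\lesssim1+\kappa/R$. Both $W$ and $W^*$ cost $\tilde O(K^d)$ to apply.

Chebyshev iteration for $WW^*$ applies a polynomial $\Phi$ of degree $\tilde O((1+\kappa/R)\log(1/\tau))$ such that
$$\|I-WW^*\Phi(WW^*)\|\le\tau .$$
Thus $\tilde YW^*\Phi(WW^*)$ is a right inverse of $\mathcal H(S)$ up to error $\tau$. Take $S^\sharp$ to be $\alpha$ times its lower left block. This proves Theorem 2. ∎

## 4. Proof of Theorem 1

We eliminate the mesh by forming a Schur complement on a lattice. The main point is that, away from $\Gamma$, its entries are independent of the mesh up to $\tilde O(1/k)$.

### 4.1 Scaling and coercivity

Let $0<\nu\le1$ be a small constant, fixed below. Dilate space by $k/\nu$, so that $\Omega,\Gamma$ become $\Omega',\Gamma'$. We keep the names of the coefficients, elements and element maps. The element diameters become $\delta_T=kh_T/\nu$. After division by $(k/\nu)^{2-d}$, the form becomes
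$$a(u,v)=\int_{\Omega'}\big(A\nabla u\cdot\nabla\bar v-\nu^2nu\bar v\big)-i\nu\int_{\partial\Omega'}\beta u\bar v .$$
We scale $\mathsf A$ in the same way. Off $\Gamma'$, the first derivatives of $A$ and $n$ are now $O(k^{-1})$, and their second derivatives are $O(k^{-2})$.

Write $\|\cdot\|_0$ and $\|\cdot\|_1$ for the $L^2$ and $H^1$ norms, and give $V$ the norm $\|\cdot\|_1$. For fixed $\nu$, this is uniformly equivalent to the rescaled norm $\|\cdot\|_{1,k}$.

Use the Fourier transform $\hat v(\xi)=\int v(y)e^{-iy\cdot\xi}dy$, and extend functions on $\Omega'$ by zero. Define $\phi$ by $\hat\phi(\xi)=\varphi(\xi/3)$, and put
$$(\Lambda_0v)(x)=(\phi*v)(x)\qquad(x\in\mathbb Z^d).$$
Since $\hat\phi$ is supported in $(-\pi,\pi)^d$, Parseval's identity for Fourier series gives
$$\langle\Lambda_0u,\Lambda_0v\rangle_{\ell^2}=(2\pi)^{-d}\int\hat\phi^2\,\hat u\,\overline{\hat v}. \tag{11}$$

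**Lemma 6.** *If $\nu$ is small enough, depending only on $\Omega$ and $C_0$, then*
$$\operatorname{Re}a(v,v)+\|\Lambda_0v\|^2\ge c\|v\|_1^2\qquad(v\in H^1(\Omega')).$$

*Proof.* Extension by zero is bounded from $H^{1/4}(\Omega)$ to $H^{1/4}(\mathbb R^d)$ [16, Chapter 3]. Interpolating between $L^2$ and $H^1$, and then dilating, gives
$$\int|\xi|^{1/2}|\hat v|^2\le C\|v\|_0^{3/2}\big(\|\nabla v\|_0+k^{-1}\|v\|_0\big)^{1/2}.$$
Use this for $|\xi|>1$, and use (11) for $|\xi|\le1$, where $\hat\phi\ge c$. For large $k$, Young's inequality yields
$$\|v\|_0^2\le C\big(\|\nabla v\|_0^2+\|\Lambda_0v\|^2\big),$$
with $C$ independent of $\nu$.

The multiplicative trace inequality on $\Omega$ gives $\|v\|_{L^2(\partial\Omega')}\le C\|v\|_1$, uniformly in the dilation. So the terms of $a(v,v)$ that contain $n$ and $\beta$ are at most $C\nu\|v\|_1^2$. They can be absorbed when $\nu$ is small. ∎

For $x\in\Omega'\setminus\Gamma'$, put $a_x(\xi)=\xi^TA(x)\xi-\nu^2n(x)$. Fix $\nu$ so small that Lemma 6 holds and
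$$\operatorname{Re}a_x(\xi)+\hat\phi(\xi)^2\ge c>0\qquad(\xi\in\mathbb R^d). \tag{12}$$

### 4.2 Estimates on elements

A *packet centred at $x$* is a function $w$ such that $e^{ix\cdot\xi}\hat w(\xi)$ is supported in $[-3,3]^d$ and satisfies uniform Gevrey bounds as in (1). The function $\phi$ is a packet centred at $0$.

A packet is entire. Integrate by parts repeatedly in the inverse Fourier transform, and optimise the number of integrations. This gives
$$|w(y)|+|\nabla w(y)|\le C\exp\big(3d|\operatorname{Im}y|-c|\operatorname{Re}y-x|^{1/2}\big)\qquad(y\in\mathbb C^d). \tag{13}$$
Put $r_0=\log^3k$. By (13), the $H^1$ and $W^{1,\infty}$ norms of $w$ on $\mathbb R^d\setminus B(x,r_0)$ are negligible.

Let $I_h$ denote nodal interpolation. A *cutoff* is a $1$-Lipschitz function from $\mathbb R^d$ to $[0,1]$.

**Lemma 7.** *For a suitable $C_*$ in (H4), we have $\delta_T\le p$ for every element $T$. Moreover, the following hold for every mapped polynomial $v$ of degree $p$ on $T$, with nodal values $v_i$.*

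1. *Up to factors $\tilde O(1)$ in both directions, $\|v\|_{H^1(T)}^2$ equals*
$$\delta_T^{d-2}\sum_{i,j}|v_i-v_j|^2+\delta_T^d\sum_i|v_i|^2. \tag{14}$$
2. *For every cutoff $\chi$, $\ \|I_h(\chi v)\|_{H^1(T)}\lesssim\|v\|_{H^1(T)}$.*
3. *For every packet $w$, $\ \|w-I_hw\|_{W^{1,\infty}(T)}\lesssim k^{-1/2}$.*

*Proof.* (1) On $\hat T$, the $L^2$ norm, the maximum norm and the nodal $\ell^2$ norm of a polynomial of degree $p$ are comparable up to powers of $p$. This follows from the Lebesgue constant bound and Nikolskii's inequality. Apply this to $v\circ F_T$, and to $v\circ F_T$ minus a constant. The inequalities of Markov and Poincaré then give the comparison for the gradient. Scaling gives (14).

(2) This follows from part 1 and the inequality $|\chi_iv_i-\chi_jv_j|\le|v_i-v_j|+\delta_T|v_j|$.

(3) Put $\varrho=p/\delta_T$. For large $k$ we have $\varrho\le1/(C_0h_T)$, so $F_T$ is holomorphic on the polydisc of radius $\varrho$. There $|\operatorname{Im}F_T|\le Cp$, so (13) gives $|w\circ F_T|\le Ce^{Cp}$.

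If $\varrho\ge4$, Cauchy's estimates show that the Taylor polynomial of degree $p$ approximates $w\circ F_T$ in $W^{1,\infty}(\hat T)$ with error at most
$$Ce^{Cp}(2/\varrho)^{p+1}\le C(C_3\delta_T/p)^{p+1}.$$
Here $C_3\ge4$ depends only on $d$ and $C_0$.

Set $C_*=C_3/\nu$. Then (H4) gives $(C_3\delta_T/p)^p\le(C_1/k)^{1/2}\le1$. In particular $\varrho\ge4$ and $\delta_T\le p$.

Interpolation reproduces polynomials of degree $p$. By Markov's inequality, it has norm $\tilde O(1)$ from $C(\hat T)$ to $W^{1,\infty}(\hat T)$. Scaling back to $T$ gives
$$\|w-I_hw\|_{W^{1,\infty}(T)}\lesssim(1+\delta_T^{-1})(C_3\delta_T/p)^{p+1}\lesssim k^{-1/2}.\qquad∎$$

By shape regularity, there are $O(N)$ elements. Since $\delta_T\le p$, it follows that $k^d\lesssim N$.

### 4.3 The Schur complement

**A sparse version of $\Lambda_0$.** Define $(\Lambda v)(x)$ by integrating $\phi(x-y)v(y)$ only over the elements that meet $B(x,r_0)$. On $\hat T$, use a quadrature rule with positive weights and $\tilde O(1)$ points that is exact to degree $p+\lceil\log^2k\rceil$. A tensor product rule on the collapsed cube will do.

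Then $\Lambda-\Lambda_0:V\to\ell^2(\mathbb Z^d)$ is negligible. Indeed, the omitted tails are negligible by (13). For the quadrature error, note that $\phi(x-F_T)\det F_T'$ is holomorphic on the polydisc of radius $4$ and is bounded there by $\delta_T^dk^C$. Approximating it by its Taylor polynomial of degree $\lceil\log^2k\rceil$ shows that the error on $T$ is a negligible multiple of $\delta_T^d\|v\|_{L^\infty(T)}$. Finally,
$$\sum_T\delta_T^d\|v\|_{L^\infty(T)}\lesssim k^{d/2}\|v\|_0 .$$

The required values of $\phi$ are computed by the trapezoidal rule in its Fourier integral. By Poisson summation and (13), $\tilde O(1)$ points give negligible error. Each element contributes to $\tilde O(1)$ rows, so $\Lambda$ has $\tilde O(N)$ nonzero entries and costs $\tilde O(N)$ to compute.

**A coercive problem.** Put
$$b(u,v)=a(u,v)+\langle\Lambda u,\Lambda v\rangle,\qquad\mathsf B=\mathsf A+\Lambda^*\Lambda .$$
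The form $b$ is uniformly bounded on $V$, and uniformly coercive by Lemma 6. We claim that
$$\mathsf B^{-1}\text{ can be applied with negligible error at cost }\tilde O(N). \tag{15}$$
The error is measured in the operator norm from $V'$ to $V$.

Let $\mathsf G$ be the matrix of the quadratic form on $V$ obtained by summing (14) over all elements. It is symmetric, positive definite and diagonally dominant, with nonpositive off-diagonal entries. It has $\tilde O(N)$ nonzero entries.

For such a matrix, the randomised algorithms of [13, 22] construct, with high probability, a symmetric linear map $\mathsf Z$ with
$$\tfrac12\mathsf G^{-1}\le\mathsf Z\le2\mathsf G^{-1}.$$
Both the construction and each application of $\mathsf Z$ cost $\tilde O(N)$. If $\delta_T^{-1}\lesssim1$ for all $T$, then $\mathsf G$ is comparable to $I$ up to logarithms, and we use $\mathsf Z=I$ instead.

By Lemma 7(1), in the inner product defined by $\mathsf Z^{-1}$, the operator $\mathsf Z\mathsf B$ has norm at most $M$ and Hermitian part at least $1/M$, for some $1\le M\lesssim1$. Hence
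$$\|I-M^{-3}\mathsf Z\mathsf B\|^2\le1-M^{-4}$$
in that inner product. So $\lceil M^4\log^2k\rceil$ steps of Richardson iteration prove (15).

**The lattice operator.** Let $K$ be a power of two, comparable to a sufficiently large multiple of $k$. We regard a large cube containing $\Omega'$, and all nonzero rows of $\Lambda$, as part of the torus of side $K$. On $\ell^2(X)$ define
$$S^{\rm ex}=I-\Lambda\mathsf B^{-1}\Lambda^* .$$
Direct multiplication gives the Woodbury identities
$$(S^{\rm ex})^{-1}=I+\Lambda\mathsf A^{-1}\Lambda^*,\qquad\mathsf A^{-1}=\mathsf B^{-1}+\mathsf B^{-1}\Lambda^*(S^{\rm ex})^{-1}\Lambda\mathsf B^{-1}. \tag{16}$$
In particular, $\|S^{\rm ex}\|\le C$ and $\|(S^{\rm ex})^{-1}\|\le C\kappa$.

Choose $r_1\lesssim1$ with three properties: all elements have diameter at most $r_1$; row $x$ of $\Lambda$ involves only nodes in $B(x,r_1)$; and $b$ does not couple nodes more than $r_1$ apart.

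**Lemma 8.** *There is $r_2\lesssim1$, with $r_2\ge r_0+r_1$, such that $S^{\rm ex}(x,x')$ is negligible for $|x-x'|>r_2$. At cost $\tilde O(N)$ one can compute an operator $S$ with stencil radius $r_2$ such that $S-S^{\rm ex}$ is negligible.*

*Proof.* Fix $x'$, and let $u\in V$ solve
$$b(u,v)=\overline{(\Lambda v)(x')}\qquad(v\in V). \tag{17}$$
Then $\|u\|_1\le C$ and $S^{\rm ex}(x,x')=\delta_{xx'}-(\Lambda u)(x)$.

Let $\mathcal E(r)$ be the squared $H^1$ norm of $u$ on $\Omega'\setminus B(x',r)$. For $r\ge r_1$, take a cutoff $\chi$ that vanishes on $B(x',r)$ and equals $1$ outside $B(x',r+1)$. With $v=I_h(\chi u)$ we have $b(u,v)=0$. Hence
$$c\|v\|_1^2\le|b(u-v,v)|.$$

Only nodes $y$ with $r-r_1\le|y-x'|\le r+r_1+1$ contribute to the right side. So its value is unchanged if we multiply the nodal values of both arguments by a cutoff that equals $1$ on this shell and vanishes at distance $1$ from it. Put $r'=2r_1+3$. Continuity of $b$ and Lemma 7(2) now give
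$$\mathcal E(r+r')\le\|v\|_1^2\lesssim\mathcal E(r-r')-\mathcal E(r+r').$$
Thus $\mathcal E(r+r')\le(1-\epsilon)\mathcal E(r-r')$, with $\epsilon^{-1}\lesssim1$. After $\lceil\epsilon^{-1}\log^2k\rceil$ iterations, $\mathcal E$ is negligible at a radius $\tilde O(1)$. Together with the decay of $\phi$, this proves the first claim.

Let $m$ be a power of two with $2r_2<m\le4r_2$. Using (15), apply $S^{\rm ex}$ to the indicator function of each of the $m^d\lesssim1$ residue classes modulo $m$. Each ball $B(x,r_2)$ contains at most one point of each class. So these products give all entries with $|x-x'|\le r_2$, up to negligible error. ∎

### 4.4 The symbol of the Schur complement

For $x\in\Omega'\setminus\Gamma'$, define
$$s^0(x,\theta)=\frac{a_x(\theta)}{a_x(\theta)+\hat\phi(\theta)^2},\qquad S_z^0(x)=(2\pi)^{-d}\int_{[-\pi,\pi]^d}s^0(x,\theta)e^{-iz\cdot\theta}\,d\theta .$$
Put $r_3=2r_2+2r_1+3$.

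**Lemma 9.** *If $x\in\Omega'\cap\mathbb Z^d$, $\operatorname{dist}(x,\Gamma')>r_3$ and $|z|\le r_2$, then*
$$|S_z(x)-S_z^0(x)|\lesssim1/k .$$

*Proof.* On $H^1(\mathbb R^d)$, define the form with frozen coefficients
$$b_x(u,v)=(2\pi)^{-d}\int(a_x+\hat\phi^2)\,\hat u\,\overline{\hat v}.$$
The coefficients vary by $\tilde O(1/k)$ on $B(x,r_3)$. So, by (11),
$$|b(u,v)-b_x(u,v)|\lesssim k^{-1}\|u\|_1\|v\|_1\quad\text{for }u,v\in V\text{ supported in }B(x,r_3). \tag{18}$$

**Exact solutions of the frozen problem.** Put $x'=x+z$, and define $w,w'$ by
$$\hat w=\frac{e^{-ix'\cdot\xi}\,\hat\phi}{a_x+\hat\phi^2},\qquad\widehat{w'}=\frac{e^{-ix\cdot\xi}\,\hat\phi}{\overline{a_x}+\hat\phi^2}.$$
By (12), these are packets centred at $x'$ and $x$. For all $v\in H^1(\mathbb R^d)$,
$$b_x(w,v)=\overline{(\Lambda_0v)(x')},\qquad b_x(v,w')=(\Lambda_0v)(x). \tag{19}$$
Also, directly from the definitions,
$$b_x(w,w')=\delta_{z0}-S_z^0(x). \tag{20}$$

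**Their finite element approximations.** Let $\chi$ be a cutoff that equals $1$ on $B(x,2r_2)$ and vanishes outside $B(x,2r_2+1)$. Put $w_h=I_h(\chi w)$ and $w_h'=I_h(\chi w')$. Then
$$\|w-w_h\|_{H^1(\mathbb R^d)}+\|w'-w_h'\|_{H^1(\mathbb R^d)}\lesssim k^{-1/2}. \tag{21}$$
To see this, consider the elements that meet $B(x,2r_2+1)$. Their union has volume $\tilde O(1)$. Outside it, $w_h=0$ and $w$ is negligible. Inside it,
$$w-w_h=(w-I_hw)+I_h\big((1-\chi)I_hw\big).$$
Lemma 7(3) bounds the first term. The second term is supported on elements where $w$ is negligible in $W^{1,\infty}$. There $I_hw$ is $\tilde O(k^{-1/2})$ in $W^{1,\infty}$, so Lemma 7(2) bounds this term too. The argument for $w'$ is the same.

**Residuals.** We next show that, for every $v\in V$,
$$\big|\overline{(\Lambda v)(x')}-b(w_h,v)\big|+\big|(\Lambda v)(x)-b(v,w_h')\big|\lesssim k^{-1/2}\|v\|_1. \tag{22}$$
The left side depends only on the nodal values of $v$ in $B(x,2r_2+r_1+1)$. By Lemma 7(2), we may therefore assume that $v$ is supported in $B(x,r_3)$. Then (22) follows from (18), (19) and (21).

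**Duality.** Let $u$ solve (17). Coercivity and the first bound in (22) give $\|u-w_h\|_1\lesssim k^{-1/2}$. Apply the second bound in (22) with $v=u-w_h$. Then use (17), followed by (18) and (19):
$$\begin{aligned}(\Lambda u)(x)&=(\Lambda w_h)(x)+b(u-w_h,w_h')+\tilde O(1/k)\\&=(\Lambda w_h)(x)+\overline{(\Lambda w_h')(x')}-b(w_h,w_h')+\tilde O(1/k)\\&=b_x(w_h,w')+b_x(w,w_h')-b_x(w_h,w_h')+\tilde O(1/k)\\&=b_x(w,w')-b_x(w-w_h,w'-w_h')+\tilde O(1/k).\end{aligned}$$
By (21), the second term in the last line is $\tilde O(1/k)$. Up to a negligible error, $S_z(x)=\delta_{z0}-(\Lambda u)(x)$. The lemma now follows from (20). ∎

### 4.5 Conclusion

Let $\Sigma$ consist of the lattice points within distance $r_3$ of the dilated grid cells that meet $\Gamma'$. We verify the hypotheses of Theorem 2 with $R=K$ and $C_2$ sufficiently large.

**(L1).** By (H2), the $r$-neighbourhood of $\Gamma'$ has volume $O(k^{d-1}r)$ for $r\le k/\nu$. Hence $\#X_r\lesssim k^{d-1}r$ for all $r\ge1$. The bound is trivial when $r$ is comparable to $k$ or larger.

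At points outside $\Omega'\cup\Sigma$, the rows of $S$ are those of the identity. Conditions (L2) and (L3) are immediate there. So let $x\in\Omega'\setminus\Sigma$.

**(L2).** If $y$ is a lattice vector with $|y|<\rho(x)$, the solid cube $B(x,|y|)$ lies in $\Omega'\setminus\Gamma'$. By (12) and the chain rule, the first and second derivatives of $S_z^0$ on this cube are $O(k^{-1})$ and $O(k^{-2})$. So its first difference is $O(|y|/k)$ and its second difference is $O(|y|^2/k^2)$. The latter is $O(1/k)$ when $|y|\le\sqrt K$. Lemma 9 transfers both bounds to $S_z$, up to logarithms.

**(L3).** The function $1-s^0(x,\cdot)$ is supported in $[-3,3]^d$ and satisfies Gevrey bounds. Hence $|S_z^0(x)|\le Ce^{-c|z|^{1/2}}$. With Lemma 9 this gives $|s-s^0|\lesssim1/k$. For $t\ge K^{-1/2}$, the inequality $|s(x,\theta)|\le t$ therefore implies
$$\big|\operatorname{Re}(\theta^TA(x)\theta)-\nu^2\operatorname{Re}n(x)\big|\le Ct .$$
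The quadratic form is uniformly positive definite. Its sublevel set at height $E\ge0$ has volume $c_xE^{d/2}$ with $c_x\le C$. As $d\ge2$, this volume is Lipschitz in $E$ on bounded intervals. So the set in (L3) has measure $O(t)$ for $t\le1$, and for $t>1$ this bound is trivial.

Since $\kappa\le k^{C_1}$ and $S-S^{\rm ex}$ is negligible, we have $\|S^{-1}\|\le C\kappa$. Apply Theorem 2 with tolerance $e^{-\log^2k}$. We obtain a map $S^\sharp$ of cost $\tilde O(k^d+\kappa k^{d-1})$ such that $S^\sharp-(S^{\rm ex})^{-1}$ is negligible.

Define $\mathsf P$ by the formula for $\mathsf A^{-1}$ in (16), using $S^\sharp$ in place of $(S^{\rm ex})^{-1}$ and the map (15) in place of $\mathsf B^{-1}$. Then $\mathsf P-\mathsf A^{-1}:V'\to V$ is negligible. Hence $I-\mathsf P\mathsf A$ is negligible on $V$, and its norm with respect to $\|\cdot\|_{1,k}$ is at most $1/2$ for large $k$.

Since $k^d\lesssim N$, the total cost is $\tilde O(N+\kappa k^{d-1})$. Finally, the iteration $u\leftarrow u+\mathsf P(f-\mathsf Au)$, started from $0$, at least halves the error at each step. This proves Theorem 1. ∎

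## 5. Further remarks

**Finite differences.** Theorem 2 applies directly to the five-point and seven-point schemes with a fixed number of points per wavelength and piecewise $C^{1,1}$ coefficient $n$. Extend the matrix by the identity outside the domain, and let $\Sigma$ cover the boundary and the interfaces. The symbol is
$$\sum_i4\sin^2(\theta_i/2)-(kh)^2n(x).$$
The only critical point of the sum below height $4$ is its nondegenerate minimum, so (L3) holds if $(kh)^2\operatorname{Re}n\le3$. If the scaled matrix has inverse of norm $O(k)$, the system is solved deterministically in $\tilde O(k^d\log(1/\tau))$ operations.

**Rougher media.** Suppose that $A$ and $n$ are only piecewise $C^s$, with $0<s\le2$. Here $s=1$ means Lipschitz and $s=2$ means $C^{1,1}$. Take $R=k^{2s/(2+s)}$.

The errors in (18) and Lemma 9 become $\tilde O(k^{-\min(s,1)})$, which is $\tilde O(1/R)$. Second differences over distances up to $\sqrt R$ are $O((\sqrt R/k)^s)=O(1/R)$. So (L1)–(L3) still hold, and the cost in Theorem 1 becomes $\tilde O(N+\kappa k^d/R)$. For piecewise Lipschitz media with $\kappa=O(k)$, this is $\tilde O(N+k^{d+1/3})$.

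**Nodes of high degree.** Nodal sets as in (H3) exist for every $p$. On each face $F$ of the mesh, of any dimension, take Fekete points in reference coordinates for the space $b_F\mathbb P_{p-\dim F-1}$. Here $b_F$ is the product of the barycentric coordinates of $F$.

The corresponding cardinal functions are bounded by $1$ on $F$. Markov's inequality gives $\|v\|_{L^\infty(F)}\le Cp^C\|b_Fv\|_{L^\infty(F)}$ for $v\in\mathbb P_p$. So the cardinal functions extend, in barycentric coordinates, to the adjacent elements with polynomially bounded norm. Interpolating on faces in order of increasing dimension then gives a Lebesgue constant polynomial in $p$.

**What is not proved.** The theorems count operations in exact arithmetic, and we give no rounding error analysis. The powers of $\log k$ are large, and we make no claim that the algorithm as written is competitive in practice. The cost is linear in $\kappa$, so it need not be nearly linear in $N$ at strongly trapped frequencies.
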